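\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\newtheorem{case}{Case}

\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\EE}{\mathbf{E}}

\begin{document}

\title[Sets forming few directions]{On the sets of $n$ points forming at most $n\exp(c\sqrt{\log n})$ directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $n$ points in general position which determine at most $Kn$ directions lie on a conic, with at most $2K$ exceptions, whenever $n$ is large and $K\leq \exp(c\sqrt{\log n})$. This range is optimal apart from the value of $c$. For larger $K$, every set that fails the conclusion has only $K^{O(1)}n$ differences. We deduce two sharp forms of Jamison's conjecture for large $n$. With at most $2n-7$ directions, the set is contained in an ellipse together with its centre. With $m<\frac32(n-1)$ directions, it is contained in an affinely regular $m$-gon.
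\end{abstract}

\maketitle

\section{Introduction}

Answering a question of Scott~\cite{Scott}, Ungar~\cite{Ungar} proved that $n$ non-collinear points of $\mathbb R^2$ determine at least $2\lfloor n/2\rfloor$ directions, or slopes. For points in general position (no three on a line), Jamison~\cite{Jamison} showed that the minimum is $n$, and that only the affine images of the regular $n$-gon attain it. He also recorded the conjecture that, for some constant $c_1$, a set in general position with $m\leq 2n-c_1$ slopes is contained in an affinely regular $m$-gon.

Pilatte~\cite{Pilatte} settled the case $m=n+1$ for all $n\geq 7$. In an addendum he went further for large $n$, using the structure theorem of Green and Tao~\cite{GreenTao}, and he later announced the range $m\leq n+cn^{1/6}$~\cite{Poster}. Makhul and Pinchasi~\cite{MakhulPinchasi} disproved the conjecture at $m=3n/2$, and proved it below this value for large sets already known to lie on a conic. They also report work of Pinchasi and Polyanskii on the range $m\leq n+O(\sqrt n)$.

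For larger $m$, Elekes~\cite{Elekes} conjectured that a large set with $O(n)$ slopes has many points on a possibly degenerate conic. Elekes and Szab\'o~\cite{ElekesSzabo} proved this for points on an algebraic curve of bounded degree, and Solymosi~\cite{Solymosi} under additional combinatorial assumptions. The recent preprint~\cite{Cubic} treats the related problem of finding a cubic curve in a set with quadratically many collinear triples. These results all concern the regime in which $m/n$, or its analogue, is bounded.

In this paper, we determine how fast $K=m/n$ may grow before the conic disappears. We prove that a large set in general position has all but $2K$ of its points on a conic as long as
\[
K\leq \exp\bigl(c\sqrt{\log n}\bigr).
\]
A construction of Behrend type~\cite{Behrend,EFPR} shows that this fails completely if $c$ is replaced by a large constant. The number $2K$ cannot be lowered below $2K-2$. Theorem~\ref{thm:main} also allows collinear points, which gives Elekes's conjecture in the same range. It applies to every $K$: a set in general position that is not essentially on a conic satisfies $|S-S|\leq (2K)^{C}n$.

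As a consequence, we find the exact thresholds in Jamison's problem for large $n$ (Corollary~\ref{cor:jamison}). The conjectured conclusion holds when $m<\frac32(n-1)$. It fails at $m=\frac32(n-1)$, so the modified conjecture of~\cite{Poster}, with $m<\frac32 n$, is slightly too strong. The weaker conclusion that the set lies in an ellipse together with its centre holds with $c_1=7$, but not with $c_1=6$. Unlike~\cite{Pilatte}, we do not obtain an explicit lower bound for $n$, and we have not computed $c$ or $C$.

The proof has two independent halves. In Section~\ref{sec:many} we show that a set with few slopes and many differences is essentially on a conic. Small configurations that are not on a conic are determined by their slopes, so they have many homothetic copies. We propagate this to larger and larger configurations, until the copies overlap and produce translations. In Section~\ref{sec:few} we show that a set in general position has at least $n\exp(c\sqrt{\log n})$ differences. This uses the theorem of Gowers, Green, Manners and Tao~\cite{GGMT}.

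\section{Results}

\subsection{Preliminary Remarks}

Throughout, $S\subset\mathbb R^2$ is a set of $n\geq2$ points with at most $Kn$ slopes and at most $\ell$ points on any line, where $K\geq 1$ and $\ell\geq 2$. We choose coordinates so that no two points of $S$ have the same abscissa. As in~\cite{Pilatte}, $\nabla pq$ is the slope of the line $pq$. A \emph{homothety} is a map $p\mapsto\lambda p+p_0$ with $\lambda\in\mathbb R\setminus\{0\}$, so translations are included.

We use Pl\"unnecke's inequality and Ruzsa's inequality $|A-B||U|\leq|A+U||B+U|$; see~\cite{TaoVu}. We also use the Szemer\'edi--Trotter theorem~\cite{ST}: $P$ points and $L$ lines have $O((PL)^{2/3}+P+L)$ incidences. In particular, for $k\geq2$, only $O(L^2/k^3+L/k)$ points lie on at least $k$ of the lines.

Given a set of slopes $I$ and a non-collinear triple $p=(p_1,p_2,p_3)$, let $X_I(p)$ be the set of points of the plane that lie, for each $i$, on a line through $p_i$ with slope in $I$. Note that $X_I(gp)=gX_I(p)$ for every homothety $g$.

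\begin{lemma}\label{lem:pencils}
If $A\subset S$ and $|A|,|I|\leq s$, where $s\geq2$, then $\sum_p|X_I(p)|=O(\ell^3s^4\log s)$, the sum being over the non-collinear triples of $A$.
\end{lemma}

\begin{proof}
At most $s^2$ lines with slope in $I$ meet $A$. A point of some $X_I(p)$ lies on $k$ of them, with $2\leq k\leq s$, and it is counted at most $(\ell k)^3$ times. Each dyadic range of $k$ contributes $O(\ell^3(s^4+s^2k^2))$.
\end{proof}

The next lemma is a form of a theorem of Bolker and Roth~\cite{BolkerRoth}. It is the source of all our conics.

\begin{lemma}\label{lem:rigid}
Let $a_1,a_2,a_3,b_1,b_2,b_3$ be in general position and not on a conic. Then the nine slopes $\nabla a_ib_j$ determine these points up to a homothety.
\end{lemma}

\begin{proof}
Suppose that $\nabla a_i'b_j'=\nabla a_ib_j$ for all $i,j$. Let $F,G$ be the affine maps with $Fa_i=a_i'$ and $Gb_j=b_j'$. Let $\alpha,\beta$ be the affine functions that agree with $\det(x,Fx)$ at the $a_i$ and with $\det(y,Gy)$ at the $b_j$, respectively. The function
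\[
\alpha(x)+\beta(y)-\det(y,Fx)-\det(x,Gy)
\]
is affine in each variable, and at $(a_i,b_j)$ it equals $\det(b_j-a_i,b_j'-a_i')=0$. So it vanishes identically, and $\det(x,Fx)-\alpha(x)=\beta(x)-\det(x,Gx)$. This polynomial of degree at most two vanishes at the six points, hence is zero. Its quadratic part shows that the linear part of $F$ is scalar. Now $b_j'$ and $Fb_j$ lie on the same two non-parallel lines through $a_1'$ and $a_2'$, so they are equal. The scalar is not zero, as $a_1'\neq b_1'$.
\end{proof}

We need the following case of a theorem of Petridis, Roche-Newton, Rudnev and Warren \cite[Theorem~2.1]{PRRW}, obtained by viewing homotheties as affine maps of $\mathbb C$.

\begin{proposition}\label{prop:energy}
Let $G$ be a finite set of homotheties. Suppose that at most $M$ of them have the same ratio, and that at most $M$ of them agree at any one point. Then the equation $g_1^{-1}g_2=g_3^{-1}g_4$ has $O(M^{1/2}|G|^{5/2})$ solutions in $G$.
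\end{proposition}

Finally, we show that a conic which contains many points of $S$ contains nearly all of them. For a non-degenerate conic $\Gamma$, put $Y=S\cap\Gamma$. Call a point of $S$ \emph{stray} if it is neither on $\Gamma$ nor the centre of $\Gamma$. Let $D_Y$ be the set of slopes of $Y$, and $D_z$ the set of slopes joining $z$ to $Y$.

\begin{lemma}\label{lem:stray}
Suppose that $n\to\infty$, $K=n^{o(1)}$ and $|Y|=n^{1-o(1)}$.
\begin{enumerate}
\item If $z$ is stray, then $|D_z\cap D_Y|\leq n^{2/3+o(1)}$. The same bound holds for $|D_z\cap D_{z'}|$ if $z,z'$ are distinct stray points that are not symmetric about the centre.
\item For large $n$ we have $|S\setminus\Gamma|\leq 4K$, and $|S\setminus\Gamma|\leq2K$ if $\ell=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a complex affine transformation, $\Gamma$ is $\{(x,1/x)\}$ or $\{(x,x^2)\}$. We identify it with the group $G=\mathbb C^*$ or $G=\mathbb C$. The slope of a chord is $-1/(x_1x_2)$ or $x_1+x_2$. Writing $G$ additively, we get $|Y+Y|=n^{1+o(1)}$, and then $|Y+Y+Y+Y|=n^{1+o(1)}$.

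Let $U$ be $Y$ or $Y+Y$, and let $\mathcal C\subset G^2$ be an irreducible curve of bounded degree that is not a coset of a subgroup. We claim that $|\mathcal C\cap(Y\times U)|\leq n^{2/3+o(1)}$, by the argument of~\cite{ENR}. The stabiliser of $\mathcal C$ has bounded order. Indeed, it is trivial if $G=\mathbb C$, and otherwise it is annihilated by two independent ratios of monomials of the equation of $\mathcal C$. Split $(Y+Y)\times(U+U)$ into $O(1)$ classes, each meeting every coset of the stabiliser at most once. By B\'ezout's theorem, two points of a class lie on $O(1)$ translates of $\mathcal C$, and two distinct translates share $O(1)$ points. Under these conditions, $P$ points and $L$ complex curves of bounded degree have $O_\varepsilon(P^{2/3+\varepsilon}L^{2/3}+P+L)$ incidences~\cite{SSZ}. Applied to the translates by $Y\times U$, this gives $|Y||U|\cdot|\mathcal C\cap(Y\times U)|\leq n^{8/3+o(1)}$, as claimed.

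The slope from $z=(p,q)\notin\Gamma$ to the point of parameter $x$ is
\[
f_z(x)=\frac{1-qx}{x(x-p)}\qquad\text{or}\qquad f_z(x)=x+p+\frac{p^2-q}{x-p},
\]
a rational function of degree two. In the first case, the graph of $-1/f_z$ is a coset only if $z=0$. If the curve $f_z(x)=f_{z'}(x')$ contains a one-dimensional coset, then comparing degrees gives $x'=\alpha x^{\pm1}$ on it. The exponent is $+1$, because both functions have a pole at $0$ and a zero at $\infty$. Comparing coefficients then gives $\alpha=\pm1$ and $z'=\pm z$. In the second case, the graph of $f_z$ is not a line, and $f_{z'}(\alpha x+\beta)=f_z(x)$ forces $\alpha=1$, $\beta=0$ and $z'=z$. This proves (1).

Take $j\leq n^{1/4}$ stray points, no two of them symmetric. Since $|D_z|\geq|Y|/2$, part (1) gives
\[
Kn\geq|Y|-1+j\bigl(|Y|/2-n^{11/12+o(1)}\bigr).
\]
So $j=n^{o(1)}$, and we may take a maximal such family. Then $n-|Y|\leq2j+1$, and the inequality yields $j\leq2(K-1)+o(1)$. If $\ell=2$, then $|D_z|=|Y|$, and we get $j\leq K-1+o(1)$.
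\end{proof}

\subsection{Sets with Many Differences}\label{sec:many}

In this subsection we consider a sequence of sets $S$ such that
\begin{equation}\label{eq:hyp}
R:=|S-S|/n\to\infty\qquad\text{and}\qquad K\ell\ln n=R^{o(1)}.
\end{equation}
We pass to subsequences without comment. Logarithms, entropies $\HH$ and mutual informations $\II$ are taken in base $R$. Put $N=\log n$. Then $N\geq1$, and $N$ may be unbounded. We write $x\lesssim y$ for $x\leq y+o(1)$, and $x\approx y$ for $x=y+o(1)$.

We use entropy to keep track of exponents, much as coarse dimension is used in~\cite{BaysBreuillard}. All random variables take at most $\exp(R^{o(1)})$ values. A finite family of them is \emph{flat} if every subtuple $Y$ takes each of its values with probability $R^{-\HH(Y)+o(1)}$. Given any value of another subtuple $Z$, the variable $Y$ then takes $R^{\HH(Y|Z)+o(1)}$ values, each with probability $R^{-\HH(Y|Z)+o(1)}$.

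Any family becomes flat after conditioning on a suitable event of probability $R^{-o(1)}$. To find it, first pigeonhole on the dyadic size of the probability of each subtuple. Then repeatedly delete the values whose probability has fallen below a small constant divided by the number of values that survived the pigeonholing. On the other hand, conditioning a flat family on any event of probability $R^{-o(1)}$ changes its entropies by $o(1)$, since supports shrink and probabilities grow by a factor at most $R^{o(1)}$.

We therefore \emph{flatten the family whenever variables are introduced}, including functions of earlier ones, and \emph{we may assume any event of probability $R^{-o(1)}$}. In particular, we may exclude any event that would lower some entropy by a positive constant. For example, if $p\in S$ and $\HH(p|Z)$ is bounded away from zero, we may assume that $p$ avoids a line determined by $Z$.

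A \emph{copy of $Y$ over $Z$} is a variable $Y'$ which, given $Z$, has the same law as $Y$ and is independent of all earlier variables. Thus $(Y',Z)$ has the same entropies as $(Y,Z)$, and the entropy of $Y'$ given all earlier variables is $\HH(Y|Z)$. The tuples involved here are already flat, so these facts survive flattening up to $o(1)$.

Three simple facts will be used repeatedly. First,
\begin{equation}\label{eq:common}
\HH(Y|Z)\leq\HH(Y|a,Z)+\HH(Y|b,Z)+\II(a;b|Z).
\end{equation}
Second, suppose that, for each value of $Z$, the integers $V$ and $W$ are monotone functions of one ordered variable. Then $(V,W)$ takes no more values than $V$ and $W$ together, so
\begin{equation}\label{eq:mono}
\HH(V,W|Z)\approx\max\bigl(\HH(V|Z),\HH(W|Z)\bigr).
\end{equation}
Third, for a random homothety $g$ and a random point $p$,
\begin{equation}\label{eq:cost}
\HH(g|Z)-\HH(g|Z,gp)=\II(gp;g|Z)=\HH(gp|Z)-\HH(p|g,Z).
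\end{equation}
We call this quantity the \emph{cost} of revealing $gp$.

\begin{lemma}\label{lem:twothirds}
Let $t>0$ be bounded away from zero. Let $x,y$ be distinct random points of $S$ with $\HH(x|g,Z)\approx\HH(y|g,Z)\approx t$, $\HH(x,y|g,Z)\approx2t$ and $\HH(\nabla xy|Z)\lesssim t$. Then
\[
\II(gx;g|Z,gy)\lesssim\tfrac23\,\II(gx;g|Z).
\]
\end{lemma}

\begin{proof}
Put $\theta=\II(gx;g|Z)$, so that $\HH(gx|Z)\approx t+\theta$. Let $L$ be the line through $gx$ and $gy$. Since $(g,L)$ determines $(x,y)$ up to $\ell^2$ choices, $\HH(L|Z)\gtrsim2t$ and $\HH(L|gx,Z)\gtrsim t$. The Szemer\'edi--Trotter theorem, for a fixed value of $Z$, gives
\[
\HH(gx,L|Z)\lesssim\max\bigl(\tfrac23\HH(gx|Z)+\tfrac23\HH(L|Z),\ \HH(gx|Z),\ \HH(L|Z)\bigr).
\]
The left side exceeds the middle term by at least $t-o(1)$. Either of the other terms gives $\HH(gx|L,Z)\lesssim\frac23\theta$. As $gy$ and $\nabla xy$ determine $L$, we get $\HH(gx|Z,gy)\lesssim t+\frac23\theta$. Now use \eqref{eq:cost}.
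\end{proof}

\begin{proposition}\label{prop:many}
Under \eqref{eq:hyp}, along a subsequence, some non-degenerate conic contains $n^{1-o(1)}$ points of $S$.
\end{proposition}

\begin{proof}
An \emph{edge} is a pair $e=(a,b)$ of points of $S$ with $a$ to the left of $b$. We start with a uniformly random edge, its vector $v=b-a$ and its slope $\sigma$. Then
\[
\HH(e)\approx2N,\qquad\HH(\sigma)\approx\HH(b|a)\approx N,\qquad\HH(v)\approx N+\rho
\]
for some constant $0\leq\rho\leq1$.

\begin{claim}\label{cl:periods}
There is a set $T$ with $\log|T|\gtrsim N-\frac53\rho$ and $\log|S-T|\lesssim N$. Moreover, $\rho\geq\frac35$.
\end{claim}

\begin{proof}[Proof of claim]
Let $b'$ be a copy of $b$ over $a$, and let $g$ be the translation by $-a$. Revealing $gb$ costs $\rho+o(1)$. By Lemma~\ref{lem:twothirds}, revealing $gb'$ afterwards costs at most $\frac23\rho+o(1)$. So $\HH(a|gb,gb')\gtrsim N-\frac53\rho$. Let $D$ be the set of all slopes of $S$. We may assume that $a,b,b'$ are not collinear and, by Lemma~\ref{lem:pencils} and Markov's inequality, that $\log|X_D(a,b,b')|\lesssim N$. Fix a value of $(gb,gb')$, and let $T$ be the set of corresponding values of $a$. Then $S-T\subset X_D(0,gb,gb')$. Finally, $|S-S||T|\leq|S-T|^2$ gives $\frac53\rho\geq1$.
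\end{proof}

We now localise the edge. For $0<t\leq N$, let $s_t$ be the power of two in $[R^t,2R^t)$. Cut the increasing list of slopes of $S$ into \emph{blocks} of $s_t$ consecutive slopes, and let $I_t$ be the block containing $\sigma$. The \emph{level} of a point $p$ at a given slope is the number of points of $S$ strictly below the line through $p$ with that slope. Let $W_t$ be the level of $a$ at $\sigma$, divided by $s_t$ and rounded down. Put $q_t=(I_t,W_t)$. Note that $q_t$ determines $q_{t'}$ for $t'\geq t$.

At a given slope, at most $\ell$ points of $S$ have the same level. As the slope runs through a block, the level of a point of $S$ changes by at most $\ell s_t$. Hence the edges with a given $q_t$ have at most $R^{t+o(1)}$ endpoints in all. Also, an endpoint and $I_t$ determine $q_t$ up to $R^{o(1)}$ choices. We have the upper bounds in
\begin{equation}\label{eq:box}
\HH(I_t)\approx\HH(q_t|I_t)\approx N-t,\qquad\HH(a|q_t)\approx\HH(b|q_t)\approx t,\qquad\HH(a,b|q_t)\approx2t,
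\end{equation}
and the lower bounds follow because $\HH(e)\approx2N$.

\begin{claim}\label{cl:conic}
Suppose that, for some constant $0<t<1$, there is a random non-degenerate conic $\Gamma$ through $a$ and $b$ with $\HH(\Gamma|q_t)\approx0$. Then the proposition holds.
\end{claim}

\begin{proof}[Proof of claim]
Let $t'=\min(3t/2,N,2)$, and let $\Gamma'$ be a copy of $\Gamma$ over $(a,q_{t'})$. By \eqref{eq:box}, $\II(a;\Gamma|q_{t'})\lesssim t'-t$, so $\HH(a|\Gamma,\Gamma',q_{t'})\gtrsim t'-2(t'-t)\geq t/2$. Two distinct conics share at most four points, so we may assume $\Gamma'=\Gamma$. This gives $\HH(\Gamma|a,q_{t'})\approx0$. The same holds for $b$, and \eqref{eq:common} gives $\HH(\Gamma|q_{t'})\approx0$.

After boundedly many repetitions we reach $t=\min(N,2)$. If $t=N$, then $\HH(\Gamma)\approx0$ and $\HH(a|\Gamma)\approx N$, as required. The case $t=2$ is impossible. Indeed, $\Gamma$ has at most four chords with a given vector, so we would have $4\approx\HH(e|q_2)\lesssim\HH(\sigma|q_2)+\HH(v|\sigma)\lesssim2+\rho$.
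\end{proof}

Put $\varepsilon=\rho/20$ and $t_j=\frac9{10}\rho\,(5/9)^j$. We refer to $j=0,1,2,\dots$ as \emph{stages}. Only boundedly many will be used. From now on, $I_j$ stands for $I_{t_j}$.

We refine $q_{t_j}$ slightly. Choose $\alpha<\alpha'$, which are not slopes of $S$, so that the slopes of $S$ between them are exactly those of $I_j$. Put $\xi(x,y)=y-\alpha x$ and $\eta(x,y)=\alpha'x-y$. Two points $p,p'$ of $S$ form an edge $(p,p')$ with slope in $I_j$ if and only if $\xi(p)<\xi(p')$ and $\eta(p)<\eta(p')$. Number the points of $S$ in binary in increasing order of $\xi$, and record the longest common prefix of the numbers of $a$ and $b$. Do the same for $\eta$. The \emph{cell} $Q_j$ consists of $q_{t_j}$ and these prefixes for the stages $0,\dots,j$. An endpoint and $I_j$ still determine $Q_j$ up to $R^{o(1)}$ choices. So $\HH(Q_j|q_{t_j})\approx0$ by \eqref{eq:common}, and \eqref{eq:box} holds for $Q_j$.

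Let $\mathcal E$ be a fixed set of edges containing the support of $e$; for now, it is the set of all edges. Let $A_j$ and $B_j$ be the sets of left and right endpoints of the edges of $\mathcal E$ with cell $Q_j$. They have size $R^{t_j+o(1)}$, they decrease with $j$, and \emph{every slope from $A_j$ to $B_j$ lies in $I_j$}.

A \emph{chart of defect $\phi$} at stage $j$ is a random homothety $g$ together with a random set $X$ such that
\[
g(A_j\cup B_j)\subset X,\qquad|X|\leq R^{t_j+o(1)},\qquad\HH(g|X,I_j)\gtrsim N-\phi.
\]
Here $\phi\geq0$ is a constant. A small defect means that one set $X$ has many dense homothetic copies in $S$. Before using a chart, we always replace it by a copy over $Q_j$. Our aim is to find a chart of defect $\varepsilon$ at stage $0$.

\begin{claim}\label{cl:triple}
Let $p$ be a random triple in $A_j^3$ or in $B_j^3$, with $\HH(p|Q_j)\approx3t_j$. Let $g$ be a random homothety, and suppose that $\omega$ determines $I_j$ and $gp$. If $\HH(g|\omega)\gtrsim N-\phi$, then stage $j$ has a chart of defect $\phi$.
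\end{claim}

\begin{proof}[Proof of claim]
Say $p\in B_j^3$. By Lemma~\ref{lem:pencils} and Markov's inequality, we may assume that $p$ is not collinear and that $|X_{I_j}(p)|\leq R^{t_j+o(1)}$. The set $X_{I_j}(gp)$ is determined by $\omega$ and contains $gA_j$. Let $p'$ consist of three copies of $a$ over $Q_j$. By \eqref{eq:cost}, revealing $gp'$ costs $o(1)$. We may assume the same bound for $X_{I_j}(p')$, which contains $B_j$. Take $X=X_{I_j}(gp)\cup X_{I_j}(gp')$.
\end{proof}

\begin{claim}\label{cl:base}
For any given $j$, we may assume that stage $j$ has a chart of defect $4t_j$.
\end{claim}

\begin{proof}[Proof of claim]
Add two copies of $a$ and two copies of $b$ over $Q_j$. The six points have entropy $6t_j+o(1)$ given $Q_j$, and $2N+4t_j+o(1)$ in all. We may assume that they are in general position, and that they lie on a conic either always or never.

In the first case, the conic $\Gamma$ is determined by any five of the points. Given $\Gamma$, $Q_j$ and five of the points, the sixth therefore still has entropy $t_j+o(1)$. By the chain rule, $\HH(\Gamma|Q_j)\approx0$, and Claim~\ref{cl:conic} finishes the proof of the proposition.

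In the second case, let $\omega$ be the list of the nine slopes, so that $\HH(\omega)\lesssim N+8t_j$. Let $g$ be the homothety sending $a$ to the origin and $b$ to a point of abscissa $1$. By Lemma~\ref{lem:rigid}, $\omega$ determines the images of the six points under $g$. Hence $\HH(g|\omega)\gtrsim N-4t_j$, and Claim~\ref{cl:triple} applies.
\end{proof}

To move from one stage to the one before, we attach to $a$ a second point that gives no information about $b$. A \emph{frame} at stage $j$ is a random point $a'\in S\setminus\{a\}$, together with a variable $Z$ that determines $I_j$ and $\nabla aa'$, such that $\HH(b|a,a',Z,Q_j)\approx t_j$. Given a frame, $f$ denotes the homothety sending $a$ to the origin and $a'$ to a point of abscissa $1$. Then $(f,Z)$ and $(a,a',Z)$ determine each other, $\HH(Q_j|f,Z)\approx0$ and $\HH(f|Z)\lesssim N$.

\begin{claim}\label{cl:frame}
Consider a frame at stage $j$. Let $g$ be a random homothety, and let $\Omega$ be a variable that determines $Z,ga,ga',gb$, with $\HH(g|\Omega)\gtrsim N-\phi$.
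\begin{enumerate}
\item Stage $j$ has a chart of defect $3\phi$.
\item If $\Omega$ also determines $gx$, where $x\in A_j$ and $\HH(x|f,Z)\approx t_j$, then stage $j$ has a chart of defect $\frac53\phi$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
The variable $\Omega$ determines $gf^{-1}$, hence $fb$. So $\HH(f|Z,fb)\gtrsim N-\phi$, and \eqref{eq:cost} gives $\HH(fb|Z)\lesssim t_j+\phi$. Let $b_2,b_3$ be copies of $b$ over $(f,Z,Q_j)$. Revealing $fb_2$ and $fb_3$ costs at most $\phi+o(1)$ each. Claim~\ref{cl:triple}, for $f$ and the triple $(b,b_2,b_3)$, gives (1).

In (2) we have $\HH(f|Z,fb,fx)\gtrsim N-\phi$, and so $\II(fx;f|Z)\lesssim\phi$. Let $x'$ be a copy of $x$ over $(f,Z,Q_j)$. Since $\nabla x'b\in I_j$, Lemma~\ref{lem:twothirds} gives $\HH(fx'|Z,fb)\lesssim t_j+\frac23\phi$. Hence $\HH(f|Z,fb,fx,fx')\gtrsim N-\frac53\phi$. As $fa=0$ and $\HH(a,x,x'|Q_j)\approx3t_j$, Claim~\ref{cl:triple} applies to $(a,x,x')$.
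\end{proof}

Call $x\in A_j\setminus\{a\}$ a \emph{partner} of $a$ at stage $j$ if $\nabla ax\in I_j$. Say that stage $j$ is \emph{thick} if $a$ always has $R^{t_j-o(1)}$ partners.

\begin{claim}\label{cl:step}
If stage $j+1$ has a chart of defect $\phi$, then stage $j$ has a chart of defect $3\phi$. If stage $j+1$ is thick, then stage $j$ has a chart of defect $\frac53\phi$.
\end{claim}

\begin{proof}[Proof of claim]
Write $t,I,Q$ for the data of stage $j+1$, and $t',I',Q'$ for those of stage $j$. Note that $2t-t'>0$. By \eqref{eq:box}, $\HH(I|a,Q')\approx\HH(Q|a,Q')\approx t'-t$. Let $(g,X)$ be the given chart.

Let $J=(I^1,\dots,I^k)$ consist of $k$ copies of $I$ over $(a,Q')$. Given $I'$, the variable $J$ takes at most $R^{k(t'-t)+o(1)}$ values. So, given $I'$, its mutual information with all earlier variables is $o(1)$. For a point $p$ of the plane, let $w_I(p)$ be its level at the first slope of $I$, divided by $s_t$ and rounded down. Put $W^i=w_{I^i}(a)$ and $W=(W^1,\dots,W^k)$.

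Given $(Q',I,J)$, each of $w_I(a),W^1,\dots,W^k$ ranges over an interval of $R^{t'-t+o(1)}$ integers, and each value corresponds to a strip in the plane. An arrangement of $L$ lines has $O(L^2)$ faces. So $(w_I(a),W)$ takes at most $R^{2(t'-t)+o(1)}$ values. The same bound holds for $W$ given $(Q',J)$, and therefore
\[
\beta:=\HH(a|W,J,Q')\gtrsim2t-t'.
\]
Before flattening, the $k+1$ pairs $(I,w_I(a))$ and $(I^i,W^i)$ are exchangeable given $Q'$. The chain rule then gives $\HH(w_I(a)|W,J,I,Q')\leq2t'/k$. By Markov's inequality, we may first restrict to an event of probability at least $1/2$ on which $w_I(a)$ takes at most $R^{4t'/k}$ values given $(W,J,I,Q')$. All other errors below are $o(1)$ for each fixed $k$, so we may let $k$ tend to infinity slowly. Since $\HH(Q|I,w_I(a))\approx0$, we then have
\[
\HH(Q|W,J,Q')\lesssim t'-t\approx\HH(Q|a,J,Q').
\]
It follows that $\HH(a|W,J,Q)\approx\beta$.

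Put $\omega=(X,I,J)$ and $\Theta=(g,\omega,Q,b)$. We have $\HH(g|\omega)\gtrsim N-\phi$ and $\HH(a|\Theta)\approx t\approx\HH(a|J,Q)$. As $W$ is a function of $(a,J)$, this gives $\HH(a|W,\Theta)\approx\beta$.

We next express $W$ in terms of $ga$, without reference to $g$. Let $h_i=\HH(W^i|\Theta)$. Order $X$ by sweeping it with a line having the first slope of $I^i$, breaking ties in a fixed way. Cut it into groups of $\lceil R^{t-h_i}\rceil$ consecutive points, and let $V^i$ be the number of the group containing $ga$. Since $\HH(ga|\Theta)\approx t$, we have $\HH(V^i|\Theta)\approx h_i$. Given $\Theta$, both $V^i$ and $W^i$ are monotone functions of the position of $ga$ in this order. By \eqref{eq:mono}, each has entropy $o(1)$ given the other and $\Theta$. Thus, with $V=(V^1,\dots,V^k)$,
\[
\HH(ga|V,\omega)\approx\HH(a|V,\Theta)\approx\HH(a|V,W,\Theta)\approx\beta.
\]
The first relation holds because $\II(ga;\Theta|\omega)\approx0$ and $V$ is a function of $(ga,\omega)$.

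Let $a'$ be a copy of $a$ over $(V,W,\Theta)$. As $\beta$ is bounded away from zero, we may assume $a'\neq a$. We have
\[
\HH(a'|a,\Theta)\approx\beta,\qquad\HH(a'|a,J,Q')\lesssim\beta,\qquad\HH(ga'|ga,\omega)\lesssim\beta.
\]
The first two relations give $\II(a';b|a,J,Q')\approx0$. So $a'$ and $Z=(J,I',\nabla aa')$ form a frame at stage $j$. Given $\omega$, revealing $ga$ and $gb$ costs $o(1)$, because they lie in $X$. By the first and third relations, revealing $ga'$ afterwards also costs $o(1)$. We conclude by Claim~\ref{cl:frame}(1), with $\Omega=(\omega,ga,gb,ga')$.

If stage $j+1$ is thick, let $x$ be a uniformly random partner of $a$ at that stage. Its entropy given all earlier variables is $t+o(1)$, and $gx\in X$. So adding $gx$ to $\Omega$ costs $o(1)$. The slope $\nabla ax$ determines $I$, so $\HH(Q|a,x)\approx0$. Also, $\HH(Q|f,Z)\geq\HH(b|f,Z)-\HH(b|Q)\approx t'-t$. Therefore
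\[
\HH(x|f,Z)\approx\HH(Q|f,Z)+\HH(x|Q,f,Z)\gtrsim t',
\]
and Claim~\ref{cl:frame}(2) applies.
\end{proof}

We can now produce a chart of defect $\varepsilon$ at stage $0$. Choose an integer $h$ with $4t_0(25/27)^h\leq\varepsilon$. By pigeonholing on the numbers of partners at the stages $1,\dots,h$, we may assume that one of two cases holds.

\begin{case}
The stages $1,\dots,h$ are thick.\smallbreak
Claim~\ref{cl:base} at stage $h$, followed by $h$ applications of Claim~\ref{cl:step}, gives a chart at stage $0$ of defect $4t_h(5/3)^h\leq\varepsilon$.
\end{case}

\begin{case}
For some $j\leq h$ and some constant $\gamma<t_j$, the point $a$ always has at most $R^\gamma$ partners at stage $j$.\smallbreak
Replace $\mathcal E$ by the present support of $e$. Then at most $R^{t_j+\gamma+o(1)}$ pairs of points of $A_j$ have their slope in $I_j$. Choose $i>j$ with $2t_i<t_j-\gamma$. A pair of points of $A_i$ with slope in $I_i$ determines $Q_i$ up to $R^{o(1)}$ choices, whereas $\HH(Q_i|Q_j)\approx2t_j-2t_i>t_j+\gamma$. So we may assume that $A_i$ contains no such pair.

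This means that the forms $\xi$ and $\eta$ of stage $i$ order $A_i$ in opposite ways. For $p\in A_i$, the slope $\nabla pb$ is an increasing function of $\xi(b-p)/\eta(b-p)$, a ratio of positive numbers. Hence $\nabla pb$ is strictly monotone along the $\xi$-order of $A_i$, and this order depends only on $Q_i$.

Take $i'>i$, a chart $(g,X)$ of defect $4t_{i'}$ at stage $i'$, and a copy $a'\neq a$ of $a$ over $Q_{i'}$. Both $\nabla ab$ and $\nabla a'b$ lie in $I_{i'}$, so at most $|I_{i'}|$ points lie between $a$ and $a'$ in the order of $A_i$. Thus
\[
\HH(a'|a,Q_i)\lesssim t_{i'}\approx\HH(a'|a,b,Q_i),
\]
and $a'$ and $Z=(I_i,\nabla aa')$ form a frame at stage $i$. Given $(X,I_{i'})$, revealing $ga$, $gb$ and $ga'$ costs $o(1)$. Claim~\ref{cl:frame}(1) gives a chart of defect $12t_{i'}$ at stage $i$. Claim~\ref{cl:step} then gives one of defect $3^i\cdot12t_{i'}$ at stage $0$. This is at most $\varepsilon$ if $i'$ was chosen large enough.
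\end{case}

\begin{claim}\label{cl:additive}
We have $\HH(e|v,Q_0)\gtrsim t_0-3\varepsilon$.
\end{claim}

\begin{proof}[Proof of claim]
Let $(g,X)$ be the chart just found. Fix a value of $(X,Q_0)$, let $G$ be the set of corresponding values of $g$, and write $A=A_0$. Since $\HH(Q_0|I_0)\approx N-t_0$, we have $|G|\geq R^{t_0-\varepsilon-o(1)}$. The sets $gA$ have density $R^{-o(1)}$ in $X$. By the Cauchy--Schwarz inequality, $|A\cap g^{-1}g'A|\geq R^{t_0-o(1)}$ for $|G|^2R^{-o(1)}$ pairs $g,g'\in G$. At most $R^{t_0+o(1)}$ homotheties map this many points of $A$ into $A$, because a given pair of points is mapped into $A$ by at most $\ell|A|$ homotheties. By Cauchy--Schwarz again, $g_1^{-1}g_2=g_3^{-1}g_4$ has at least $|G|^3R^{-\varepsilon-o(1)}$ solutions.

By Proposition~\ref{prop:energy}, some $M\geq R^{t_0-3\varepsilon-o(1)}$ elements of $G$ have the same ratio or agree at a point. Suppose that they all send $p$ to $p'$. Then the preimages of any $y\neq p'$ are distinct and collinear, so $M(|A|-1)\leq\ell|X|$, which is false. So they are the maps $z\mapsto\lambda(z+u)$ for $u$ in a set $U$ of size $M$. Then $|A_0+U|,|B_0+U|\leq|X|$, and Ruzsa's inequality gives $|B_0-A_0|\leq R^{t_0+3\varepsilon+o(1)}$. Thus $\HH(v|Q_0)\lesssim t_0+3\varepsilon$, while $\HH(e|Q_0)\approx2t_0$.
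\end{proof}

So an edge has many translates in its own cell. We now show that the set $T$ of Claim~\ref{cl:periods} provides translates in many different cells. Put $\tau=\log|T|$.

\begin{claim}\label{cl:spread}
We have $\HH(Q_0|v)\gtrsim\tau-\varepsilon$.
\end{claim}

\begin{proof}[Proof of claim]
Let $u$ be uniform in $T$ and independent of $e$, and put $y=(a-u,b-u)$. Then $\HH(y)\lesssim2N$, so $\HH(u|y)\approx\tau$. Write $W=W_{t_0}$. As $y$ determines $v$, it suffices to rule out $\HH(W|y)\leq\tau-\varepsilon$.

Suppose that this inequality holds. Order $T$ by sweeping it with a line of slope $\sigma$, and cut it into groups of $\lceil R^\varepsilon\rceil$ consecutive points. Let $V$ be the number of the group containing $u$. Given $y$, both $V$ and $W$ are monotone functions of the position of $u$. By \eqref{eq:mono}, $\HH(V,W|y)\lesssim\tau-\varepsilon$, and so $\HH(u|y,V,Q_0)\gtrsim\varepsilon$.

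Let $u'$ be a copy of $u$ over $(y,V,Q_0)$. The point $b'=b+u'-u$ lies in $B_0$, so $\nabla ab'\in I_0$. We may assume that $b'$ is not on the line $ab$. The vectors $v$ and $v+u'-u$ then have the distinct slopes $\sigma$ and $\nabla ab'$, and these slopes determine $v$ once $u'-u$ is known. Hence
\[
N+\rho\approx\HH(v|u)\leq\HH(\sigma)+\HH(u'|u,\sigma)+\HH(\nabla ab'|\sigma)\lesssim N+\varepsilon+t_0=N+\tfrac{19}{20}\rho,
\]
which is false.
\end{proof}

Claims \ref{cl:periods}, \ref{cl:additive} and \ref{cl:spread} together give
\[
N-\rho\approx\HH(e|v)=\HH(Q_0|v)+\HH(e|v,Q_0)\gtrsim N-\tfrac53\rho+t_0-4\varepsilon=N-\tfrac{29}{30}\rho.
\]
This is impossible, since $\rho\geq\frac35$. So one of our applications of Claim~\ref{cl:base} must have produced a conic.
\end{proof}

\subsection{Sets with Few Differences}\label{sec:few}

We return to natural logarithms, and we no longer flatten random variables. All of them take finitely many values in an abelian group, and distinct summands are independent. Let $U_V$ be uniform on $V$, and let $d[X;Y]=\HH(X-Y)-\frac12\HH(X)-\frac12\HH(Y)$ be the Ruzsa distance. We use the following facts from \cite{GGMT,GMT}.
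\begin{itemize}
\item[(E1)] The distance is non-negative and symmetric, and it satisfies the triangle inequality. Both $|\HH(X)-\HH(Y)|$ and $\HH(X-Y)-\HH(X)$ are at most $2d[X;Y]$.
\item[(E2)] $0\leq\HH(X+Y+Z)-\HH(X+Y)\leq\HH(X+Z)-\HH(X)$.
\item[(E3)] For a homomorphism $\pi$, we have $d[X;Y]\geq d[\pi X;\pi Y]+\EE\,d[X_x;Y_y]$. Here the \emph{fibres} $X_x$ and $Y_y$ are $X$ and $Y$ conditioned on $\pi X=x$ and $\pi Y=y$, with $x,y$ drawn independently from the laws of $\pi X$ and $\pi Y$.
\item[(E4)] If $X'$ has the law of $X$, then $\HH(X\pm2X')\leq\HH(X)+4d[X;X]$.
\item[(E5)] If $X$ takes values in $\mathbb F_2^k$, then $d[X;U_V]\leq11d[X;X]$ for some subgroup $V$.
\end{itemize}
Fact (E5) is the main theorem of \cite{GGMT}. Fact (E4) follows from (E2) and the inequality $\HH(P-Q)\leq\HH(P-Z)+\HH(Z-Q)-\HH(Z)$, which holds even if $P$ and $Q$ are dependent: take $P=X\pm X'$, $Q=\mp X'$ and $Z$ with the law of $X$.

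The first lemma is a dual form of the iteration by which the weak polynomial Freiman--Ruzsa theorem over $\mathbb Z$ is deduced from (E5) in~\cite{GMT}.

\begin{lemma}\label{lem:subgroup}
Let $W$ take values in a finite abelian group $F$ with $2^jF=0$, and let $d=d[W;W]$. There is a subgroup $V$ with $\HH(W+U_V)\leq\HH(W)+100d$ and $\HH(W\bmod V)\leq200jd$.
\end{lemma}

\begin{proof}
For a subgroup $V$, put
\[
\Delta(V)=\HH(W+U_V)-\HH(W)=\log|V|-\HH(W|W\bmod V).
\]
Let $\delta(V)$ be the mean distance between two fibres of $W$ over $F/V$. By (E3), the distance of $W\bmod V$ to itself is at most $d-\delta(V)$. The quantity $\Delta$ adds up along successive quotients. So if $\Delta(V)\leq100\delta(V)$ for some $V\neq0$, we conclude by induction on $|F|$. Assume that there is no such $V$. We show that the trivial subgroup works.

Let $V$ be a subgroup with $2V=0$. Some fibre has mean distance at most $\delta(V)$ to the fibres, hence distance at most $2\delta(V)$ to itself. By (E5), there is $V'\subset V$ such that the mean distance of the fibres to $U_{V'}$ is at most $23\delta(V)$. By (E1),
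\begin{equation}\label{eq:sub}
\Delta(V')\leq46\delta(V),\qquad\HH(W|W\bmod V)\leq\log|V'|+46\delta(V).
\end{equation}
If $V\neq0$, our assumption gives $\Delta(V')<\frac12\Delta(V)$ and $\log|V|\leq\log|V'|+\frac32\Delta(V)$. By induction, $\log|V|\leq3\Delta(V)$ for all such $V$.

Now apply \eqref{eq:sub} to the kernel of multiplication by $2$, and the last bound to $V'$. We get $\HH(W|2W)\leq184d$. By (E4), $d[W;2W]\leq96d$. By (E3) and (E1), $\HH(2^iW)-\HH(2^{i+1}W)\leq192d$ for every $i$. Summing over $0\leq i<j$ gives $\HH(W)\leq192jd$.
\end{proof}

\begin{proposition}\label{prop:few}
If $\ell\,|S-S|\leq e^\kappa n$ with $\kappa\geq1$, then $\log n=O(\kappa^2)$.
\end{proposition}

\begin{proof}
Put $r=\lfloor\frac15\log n\rfloor$, and suppose that $r\geq C_1\kappa^2$ for a large constant $C_1$. Implied constants do not depend on $C_1$. For $\xi\in\mathbb Z^r$, we write $\xi\cdot q=\sum\xi_iq_i$.

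\begin{claim}\label{cl:cube}
There are a random point $X$ with $d[X;U_S]=O(\kappa)$ and vectors $q_1,\dots,q_r\in\mathbb R^2$ with the following properties. First, $\epsilon\cdot q\neq0$ for every non-zero $\epsilon\in\{-1,0,1\}^r$. Second, $\HH(X\pm\xi\cdot q)\leq\HH(X)+1$ whenever $\xi\in\{0,1\}^r$ has independent coordinates.
\end{claim}

\begin{proof}[Proof of claim]
We use a minimisation in the spirit of \cite{GGMT} and of Raghavan~\cite{Raghavan}. Let $k$ be the power of two in $[r^2,2r^2)$. Choose random points $X,Y$ of $\mathbb R^2$ that minimise
\[
d[X;Y]+\tfrac1{20}\bigl(d[X;U_S]+d[Y;U_S]\bigr)
\]
to within $1/k$. As $d[U_S;U_S]\leq\kappa$, the three distances are $O(\kappa)$. By (E2), for any $T$,
\begin{equation}\label{eq:penalty}
d[X-T;U_S]\leq d[X;U_S]+\tfrac12\bigl(\HH(X-T)-\HH(X)\bigr).
\end{equation}

Let $X_1,X_2,\dots$ be independent with the law of $X$. Let $T_i$ be $X_1$ conditioned on a random value of $(X_2-X_1,\dots,X_i-X_1)$. Define $T_i'$ independently from $Y$ in the same way. Averaging over these random values, put
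\[
h_i=\EE\,\HH(T_i),\quad h_i'=\EE\,\HH(T_i'),\quad d_i=\EE\,d[T_i;T_i'],\quad G_i=h_1-h_i+h_1'-h_i'.
\]
By the chain rule, $h_i-h_{i+1}=\EE\,\HH(X-T_i)-\HH(X)$. Likewise, $h_i-h_{2i}$ is the mean distance between two independent samples of $T_i$, so it is at most $2d_i$. Apply (E3) to the pairs $(X,T_i)$ and $(Y,T_i')$ and the subtraction map. With \eqref{eq:penalty} and the choice of $X,Y$, this gives
\[
d_1+d_i-d_{i+1}\geq\EE\,d[X-T_i;Y-T_i']\geq d_1-\tfrac1{40}(G_{i+1}-G_i)-\tfrac1k.
\]
So $d_i\leq G_i/40+O(\kappa)$ for $i\leq k$, and $G_{2i}\leq G_i+4d_i\leq1.1\,G_i+O(\kappa)$. It follows that $G_k=O(\kappa k^{1/7})\leq r/100$.

Choose $i<k$ with $h_i-h_{i+1}\leq1/(50r)$. The non-negative quantities $\HH(X-T_i)-\HH(X)$ and $\HH(X-T_i)-\HH(T_i)$ have means at most $1/(50r)$ and $G_k$. By Markov's inequality, some sample $T$ of $T_i$ satisfies
\[
\HH(X-T)-\HH(X)\leq\tfrac1{2r},\qquad\HH(T)\geq\HH(X)-\tfrac r{10}.
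\]
The first quantity is the mean, over the values $t$ of $T$, of the Kullback--Leibler divergence of $X-t$ from $X-T$. Let $T^*$ be the set of values for which this divergence is at most $1/r$. The event $E=\{T\notin T^*\}$ has probability $p\leq1/2$. By concavity of entropy,
\[
p\,\HH(T|E)\leq p\,\HH(X-T|E)\leq p\,\HH(X)+1.
\]
Hence $\HH(T)\leq2+\log|T^*|+\frac12\HH(X)$. Since $\HH(X)\geq5r-O(\kappa)$, we get $|T^*|>3^r$.

Fix $t_0\in T^*$. We can now choose $q_1,\dots,q_r\in T^*-t_0$ greedily so that the first property holds. A mutual information is at most the mean divergence of the conditional laws from any fixed law. So $\HH(X-\xi_iq_i)-\HH(X)=\II(\xi_i;X-t_0-\xi_iq_i)\leq1/r$. Summing by (E2) gives the second property with the minus sign. For the plus sign, replace $\xi_i$ by $1-\xi_i$.
\end{proof}

Let $j=\lfloor c_2r/\kappa\rfloor$, for a small absolute constant $c_2$, and let $M=2^j$. Let $u$ be uniform on $\{0,\dots,M-1\}^r$, and define
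\[
\widetilde X=(P,W)=(MX+u\cdot q,\ u\bmod M)\in\mathbb R^2\times(\mathbb Z/M\mathbb Z)^r.
\]
Then $\HH(\widetilde X)=\HH(X)+r\log M$. For two independent samples $u,u'$, the residue of $u-u'$ modulo $M$ determines $u-u'$ up to $M\xi$, where $\xi\in\{0,1\}^r$ has conditionally independent coordinates. So Claim~\ref{cl:cube} and (E2) give $d[\widetilde X;\widetilde X]\leq d[X;X]+1=O(\kappa)$.

Let $X_0^*,\dots,X_j^*$ be independent with the law of $X+\xi\cdot q$, where $\xi$ is uniform on $\{0,1\}^r$. Their mutual distance is $O(\kappa)$. Expanding $u$ in binary and using (E2) and (E4), we find
\[
\HH(P)\leq\HH\Bigl(\sum_{i=0}^j2^iX_i^*\Bigr)\leq\HH(X_0^*)+j\bigl(\HH(X_0^*+2X_1^*)-\HH(X_0^*)\bigr)\leq\HH(X)+O(j\kappa).
\]
Therefore $\HH(W|P)\geq r\log M-O(j\kappa)$.

By (E3), among the fibres $W_p=(W|P=p)$ there is one, say $W^*$, whose mean distance to the fibres is $O(\kappa)$. Then $d[W^*;W^*]=O(\kappa)$ and $\HH(W^*)\geq r\log M-O(j\kappa)$. Lemma~\ref{lem:subgroup} gives a subgroup $V$ of index $e^{O(j\kappa)}$ with $\HH(W^*+U_V)\leq\HH(W^*)+O(\kappa)$. By (E2),
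\[
\HH(W_p+U_V)\leq\HH(W_p-W^*+U_V)\leq\HH(W_p-W^*)+O(\kappa).
\]
Averaging over $p$ and using (E1), we obtain
\begin{equation}\label{eq:inv}
\HH\bigl(\widetilde X+(0,U_V)\bigr)\leq\HH(\widetilde X)+O(\kappa).
\end{equation}

If $c_2$ is small, the index of $V$ is less than $2^r$. So $V$ contains the residue of some non-zero $\epsilon\in\{-1,0,1\}^r$. Put $z=\epsilon\cdot q\neq0$, and let $\Lambda$ be uniform on $\{0,\dots,\lfloor M/r\rfloor\}$. The vector $u+\Lambda\epsilon$ takes at most $(M+M/r)^r\leq eM^r$ values, and together with $X$ it determines $\widetilde X+\Lambda(z,\epsilon)$. Hence
\[
\HH\bigl(\widetilde X+\Lambda(z,\epsilon)\bigr)-\HH(\widetilde X)\leq\II(\Lambda;u+\Lambda\epsilon)\leq1.
\]
Since $\Lambda\epsilon\in V$, this combines with \eqref{eq:inv} and (E2) to give
\[
\HH\bigl(\widetilde X+(\Lambda z,0)\bigr)\leq\HH\bigl(\widetilde X+\Lambda(z,\epsilon)+(0,U_V)\bigr)\leq\HH(\widetilde X)+O(\kappa).
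\]
In other words, $\HH(MX+\Lambda z)\leq\HH(X)+O(\kappa)\leq\log n+O(\kappa)$.

On the other hand, let $\pi$ be the projection along $z$. By (E1) and (E3),
\[
\HH(MX+\Lambda z)\geq\HH(\pi X)+\HH(\Lambda)\geq\HH(\pi U_S)-O(\kappa)+\log(M/r),
\]
and $\HH(\pi U_S)\geq\log(n/\ell)\geq\log n-\kappa$. Thus $j\log2\leq\log r+O(\kappa)$. This is false for large $C_1$, because $j+1\geq c_2\sqrt{C_1r}$ and $\kappa\leq\sqrt r$.
\end{proof}

\subsection{Main Theorem}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $S$ be a set of $n$ points in the plane, with at most $\ell\geq2$ on any line, that determines at most $Kn$ slopes, where $K\geq1$. Then at least one of the following holds.
\begin{enumerate}
\item A conic contains all but at most $4K$ points of $S$, and all but at most $2K$ if $\ell=2$.
\item $|S-S|\leq(K\ell)^Cn$ and $K\ell\geq\exp(c\sqrt{\log n})$.
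\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:few}, the first inequality of (2) implies the second. If no constant $C$ works, there is a sequence of sets for which (1) fails, with $R=|S-S|/n\to\infty$ and $K\ell=R^{o(1)}$. Proposition~\ref{prop:few} gives $\log n=O(\log^2R)$, so \eqref{eq:hyp} holds. By Proposition~\ref{prop:many}, along a subsequence, a non-degenerate conic contains $n^{1-o(1)}$ points of $S$. As $R\leq n$, we have $K=n^{o(1)}$. Lemma~\ref{lem:stray} now gives (1), a contradiction.
\end{proof}

\begin{corollary}\label{cor:jamison}
Let $n$ be sufficiently large, and let $S$ be a set of $n$ points in general position that determines exactly $m$ slopes.
\begin{enumerate}
\item If $m\leq2n-7$, then $S$ is contained in the union of an ellipse and its centre.
\item If $m<\frac32(n-1)$, then $S$ is affinely equivalent to $n$ of the vertices of a regular $m$-gon.
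\end{enumerate}
\end{corollary}

\begin{proof}
In both parts $m\leq2n-7$. By Theorem~\ref{thm:main}, a conic $\Gamma$, necessarily non-degenerate, contains $k\geq n-4$ points of $S$. We use the notation of Lemma~\ref{lem:stray}. We also use \cite[Theorem~1.5]{MakhulPinchasi}: if $k>100$ and $|D_Y|<\frac32k$, then $Y$ is contained in an affinely regular $M$-gon with $M\leq|D_Y|$. In that case $D_Y$ consists of all $M$ slopes of the polygon.

Suppose that there is a stray point $z$. By Lemma~\ref{lem:stray}(1), two stray points that are not symmetric about the centre would give $m\geq3n-o(n)$. So the points of $S\setminus\Gamma$ are collinear, and $k\geq n-2$. The same lemma gives $|D_Y|\leq m-k+o(n)<\frac32k$, so $Y$ lies in an $M$-gon as above. If $y\in Y$ and $\nabla zy\in D_Y$, then the line $zy$ is tangent to $\Gamma$ or contains a second vertex of the polygon. Such a vertex is not in $Y$. So there are at most $2+(M-k)$ such points $y$, and
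\[
m\geq M+k-2-(M-k)=2k-2\geq2n-6.
\]
This is a contradiction. Hence there is no stray point, and $k\geq n-1$.

If $\Gamma$ is a parabola or a hyperbola, the slopes of $Y$ correspond to the sums of two distinct elements of a set of $k$ real numbers, or to the products of two distinct elements of a set of $k$ non-zero real numbers. There are at least $2k-3$ sums, and as many products if all the numbers have the same sign. Otherwise there are at least $k-1$ negative and $k-3$ positive products. In each case $m\geq2k-4\geq2n-6$. So $\Gamma$ is an ellipse, which proves (1).

In (2) we have $|D_Y|<\frac32k$, so $Y$ lies in an affinely regular $M$-gon with $M=|D_Y|<\frac32k$. Suppose that the centre is in $S$. Then $Y$ has no two opposite points, which forces $M$ to be odd. No radius of an odd regular polygon is parallel to a chord, so $m\geq M+k\geq2k$, a contradiction. Thus $S=Y$ and $M=m$.
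\end{proof}

We finish with four examples in general position, which show that these statements are sharp.

\emph{The range of $K$.} The following construction is that of \cite{Behrend,EFPR}. Given $n$, let $s$ be minimal with $2^{s^2-2s}/s\geq n$. Some sphere about the origin contains $n$ points of $\{1,\dots,2^s\}^s$. A generic projection of these points is a planar set $S$ in general position, with $m\leq|S-S|\leq2^{s^2+s}\leq n\exp(O(\sqrt{\log n}))$. A non-degenerate conic has at most four chords with a given vector. So no conic contains more than $n^{1/2+o(1)}$ points of $S$.

\emph{The number of exceptions.} Take a regular $M$-gon, with $M$ large and even, and add $j$ generic pairs of points symmetric about its centre. There are at most $M+jM+j^2\leq(j+1)n$ slopes. So $2K-2$ exceptions can occur when $K$ is an integer.

\emph{The bound $2n-7$.} Take a regular $M$-gon centred at the origin, with $M$ large and even. Let $z$ be the intersection of the tangents to its circumcircle at two consecutive vertices, and add $z$ and $-z$. These two points see the vertices in the same $M$ directions. Two of these directions, as well as the direction from $z$ to $-z$, are already slopes of the polygon. So this convex polygon has at most $2M-2=2n-6$ slopes.

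\emph{The bound $\frac32(n-1)$.} Take a regular $h$-gon with $h$ odd, its image under a quarter turn about its centre, and the centre itself. The $2h$ vertices determine $3h$ slopes, and the radii of each polygon are parallel to chords of the other. So this set has $\frac32(n-1)$ slopes, and it is not in convex position.

\end{document}
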